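\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\baire}{\mathcal{N}}
\newcommand{\bb}[1]{\mathbb{{#1}}}
\newcommand{\s}[1]{\mathcal{{#1}}}
\newcommand{\ip}[1]{\langle {#1} \rangle}
\newcommand{\sm}{\smallsetminus}
\newcommand{\res}{\upharpoonright}
\newcommand{\bp}[2]{\mathbf{\Pi}_{#2}^{#1}}
\newcommand{\bs}[2]{\mathbf{\Sigma}_{#2}^{#1}}
\newcommand{\HYP}{\mathrm{HYP}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\ck}{\omega_1^{CK}}
\newcommand{\A}{\mathfrak{A}}

\title{$\Delta^1_1$ Effectivization for Classification by Countable Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
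We show that if a $\Delta^1_1$ equivalence relation is Borel reducible to a countable Borel equivalence relation, to a given recursive level of the Friedman--Stanley hierarchy, or to isomorphism of countable structures, then it has a $\Delta^1_1$ reduction of the same kind. It is enough to have a reduction on a Gandy--Harrington comeager set. So each of these properties of Borel equivalence relations is $\Pi^1_1$ in the codes, is closed under Borel-indexed sums, and can only fail for reasons of Baire category. We also extend the Hjorth--Kechris--Louveau characterization of the Friedman--Stanley hierarchy from orbit equivalence relations to all Borel equivalence relations which are classifiable by countable structures.
\end{abstract}

\section{Introduction}

A basic question about a Borel equivalence relation is what kind of complete invariants it has. These might be reals, countable sets of reals, countable sets of countable sets of reals, and so on, or they might be countable structures up to isomorphism. For reals, the Glimm--Effros dichotomy of Harrington, Kechris, and Louveau \cite{HaKL} gives an effective answer: a smooth $\Delta^1_1$ equivalence relation has a $\Delta^1_1$ reduction to equality. Thornton \cite{Th} gave a direct forcing proof of this, as part of a general method for turning Borel witnesses into $\Delta^1_1$ witnesses. In this paper we prove the corresponding theorem for all of the other kinds of invariants just listed, and for essential countability.

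There are two reasons one might not expect this. Effectivization often fails: Borel reducibility between countable Borel equivalence relations is $\bs12$-complete \cite{AK}, as is Borel 3-colorability \cite{TV}. And when it holds, it usually comes from a dichotomy theorem. But Clemens, Lecomte, and Miller \cite{CLM2} showed that, beyond smoothness, no class of Borel equivalence relations of bounded potential complexity is characterized by omitting a single Borel equivalence relation.

Write $=^\alpha$ for the $\alpha^{th}$ level of the Friedman--Stanley hierarchy \cite{FS}. So $=^0$ is equality of reals and $=^1$ is equality of countable sets of reals.

\begin{thm}\label{main}
Let $E$ be a $\Delta^1_1$ equivalence relation on $\baire$, and let $X$ be a Borel set which is comeager in the Gandy--Harrington topology (for instance, $X=\baire$).
\begin{enumerate}
\item If $E\res X$ is Borel reducible to a countable Borel equivalence relation, then $E$ is $\Delta^1_1$ reducible to a countable $\Delta^1_1$ equivalence relation.
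\item If $\alpha<\ck$ and $E\res X$ is Borel reducible to $=^\alpha$, then $E$ is $\Delta^1_1$ reducible to $=^\alpha$.
\item If $E\res X$ is classifiable by countable structures, then $E$ is $\Delta^1_1$ reducible to $=^\alpha$ for some $\alpha<\ck$, and hence to isomorphism of countable graphs.
\end{enumerate}
\end{thm}

The freedom to discard a meager set means that any reasonably definable classification can be replaced by a Borel one. This has consequences which do not mention effectivity at all. Here is one.

\begin{thm}\label{potential}
Let $1\leq\alpha<\omega_1$. A Borel equivalence relation which is classifiable by countable structures is Borel reducible to $=^\alpha$ if and only if it is potentially $\bp0{1+\alpha+1}$.
\end{thm}

Hjorth, Kechris, and Louveau \cite{HjKL} proved this for the orbit equivalence relations of closed subgroups of $S_\infty$. Theorem \ref{potential} also sharpens Friedman's theorem \cite{Fr} that a classifiable Borel equivalence relation is reducible to some $=^\alpha$.

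The earlier results closest to Theorem \ref{main} assume some extra structure on $E$. For Borel orbit equivalence relations, Hjorth proved dichotomies for classifiability \cite{Hj1} and for essential countability \cite{Hj2}. There are also dichotomies for essential countability when $E$ is hypersmooth \cite{KL}, treeable \cite{CLM1}, or a countable union of smooth subrelations \cite{dRM}. We assume only that $E$ is Borel.

The proof has three steps. First, we use the forcing and reflection method of \cite{Th} to cover $E$ by countably many $\Delta^1_1$ sets of the form $\{(y,z):k(y)=k'(z)\}$, where $k$ remembers part of the given Borel invariant. Most of these sets are too small to be useful. So second, we use the given reduction to put a Polish topology on each class and pick out a nonmeager piece of the cover. Third, we show that the corresponding value $k(y)$ is hyperarithmetic in every member of the class of $y$. Such values can be collected into sets, which lets us induct on the rank of the invariant. Category on classes plays a similar role in \cite{KL,dRM}, and studying an invariant through the sets common to all of its representatives is an idea from \cite{Sh}.

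In Section \ref{examples} we introduce the maps which carry the induction. In Section \ref{general} we prove Theorems \ref{main} and \ref{potential}, and in Section \ref{applications} we give applications. We do not settle the effectivization problem for hyperfiniteness \cite{DJK}. As we explain after Corollary \ref{category}, the analogue of Theorem \ref{main} for reducibility to $E_0$ is false.

\subsection{Conventions and Notation}

We write $\baire$ for Baire space and $\pi_i$ for projection to the $i^{th}$ coordinate. A map $h$ \textbf{separates} a set of pairs $D$ if $h(x)\neq h(y)$ for all $(x,y)\in D$. Every lightface statement below relativizes.

We treat reals as atoms, with no members. Let $\s S_0=\baire$. For $\beta>0$, let $\s S_\beta$ consist of the atoms and the nonempty countable subsets of $\bigcup_{\gamma<\beta}\s S_\gamma$. We call members of these sets \textbf{objects}. An atom is coded by itself, and a set is coded by a list of codes for its members. Write $C_\beta$ for the set of codes for objects in $\s S_\beta$, and $C_{<\beta}=\bigcup_{\gamma<\beta}C_\gamma$. Then $=^\beta$ is the relation on $C_\beta$ of coding the same object. For $\beta<\ck$ these are all $\Delta^1_1$. A map into $\s S_\beta$ is Borel or $\Delta^1_1$ if it is induced by such a map into $C_\beta$.

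Let $\HYP(w)$ be the set of objects with a $\Delta^1_1(w)$ code. For $n\in\omega$, let $n*s$ be the result of prefixing $n$ to every atom occurring in $s$. The map $(n,s)\mapsto n*s$ is injective, preserves each $\s S_\beta$, and is computable on codes. Write $\bar0$ and $\bar1$ for the constant reals.

We use the following standard facts \cite{Gao,HaKL,HMS,Ka}. The $\Delta^1_1$ sets and maps have a $\Pi^1_1$ set of indices, and $(\exists d\in\Delta^1_1(w))$ preserves $\Pi^1_1$. So the set of points missed by all $\Delta^1_1$ sets with some $\Pi^1_1$ property is $\Sigma^1_1$.
\begin{enumerate}
\item[(E1)] A $\Sigma^1_1$ set with a $\Pi^1_1$ on $\Sigma^1_1$ property has a $\Delta^1_1$ superset with that property.
\item[(E2)] Disjoint $\Sigma^1_1$ sets which are invariant under a $\Sigma^1_1$ equivalence relation are separated by an invariant $\Delta^1_1$ set.
\item[(E3)] If $R\subseteq\baire^m\times\omega$ is $\Pi^1_1$ and its projection to $\baire^m$ contains a $\Sigma^1_1$ set $A$, then there are a $\Delta^1_1$ set $B\supseteq A$ and a $\Delta^1_1$ map $\nu:B\to\omega$ with $R(x,\nu(x))$ for all $x\in B$.
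\item[(E4)] A $\Sigma^1_1$ equivalence relation contained in a $\Pi^1_1$ set $Q$ extends to a $\Delta^1_1$ equivalence relation contained in $Q$.
\item[(E5)] Every member of a countable $\Sigma^1_1(w)$ set is $\Delta^1_1(w)$.
\end{enumerate}

The Gandy--Harrington topology is generated by the $\Sigma^1_1$ sets. In this topology, $\baire_{low}=\{x:\omega_1^x=\ck\}$ is a dense open Polish subspace. It is a Borel subset of $\baire$ and carries its usual Borel sets. Analytic sets have the Baire property, so a $\sigma(\bs11)$-measurable map on a comeager Borel set is Borel on a smaller comeager Borel set.

Let $\bb P_n$ be the poset of nonempty $\Sigma^1_1$ subsets of $\baire^n$. We force over a model $M$, the transitive collapse of a countable elementary submodel of a large $H_\theta$. A tuple is \textbf{generic} if the conditions containing it form an $M$-generic filter. Every condition contains a generic tuple, and subtuples of generic tuples are generic. We will also use the following often.
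\begin{enumerate}
\item[(G)] If $\mathbf x$ is generic, $q$ is $\Sigma^1_1$, and $(\mathbf x,\mathbf w)\in q$ for some $\mathbf w$, then $\mathbf w$ can be chosen so that $(\mathbf x,\mathbf w)$ is generic.
\end{enumerate}
This holds because the projections of a set of conditions which is dense below $q$ are dense below the projection of $q$.

\section{First examples}\label{examples}

Fix a $\Delta^1_1$ equivalence relation $E$ on $\baire$. All ordinals in this section are recursive.

\begin{dfn}
Let
\[H(x)=\bigcap_{w\mathrel{E}x}\HYP(w).\]
A $\Delta^1_1$ map $h:\baire\to\s S_\beta$ is \textbf{canonical} if $h(x)\in H(x)$ for all $x$. It is \textbf{semicanonical} if either $\beta=0$, or $h(x)$ is a set and $h(x)\subseteq H(x)$ for all $x$.
\end{dfn}

The set $H(x)$ is countable and depends only on the class of $x$. It contains the recursive atoms and is closed under $s\mapsto n*s$. For codes $c\in C_\beta$, the statement that $c$ codes a member of $H(x)$ is $\Pi^1_1$. So being canonical or semicanonical is $\Pi^1_1$ in an index for the map.

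For example, every $E$-invariant $\Delta^1_1$ map is canonical. If $E$ is countable, then the identity is canonical. If $E$ is equality of countable sets of reals, then sending a list to its first entry is canonical. In general, a canonical map takes countably many values on each class. So canonical maps into $\baire$ can detect essential countability, by the following well-known criterion (see \cite{Hj2,Ka}).

\begin{prop}\label{criterion}
Suppose $h:\baire\to\baire$ is $\Delta^1_1$, takes countably many values on each $E$-class, and separates $E^c$. Then $h$ reduces $E$ to a countable $\Delta^1_1$ equivalence relation.
\end{prop}
\begin{proof}
Let $F$ be the union of the diagonal and $\{(h(x),h(y)):x\mathrel Ey\}$. Since $h$ separates $E^c$, this is a $\Sigma^1_1$ equivalence relation with countable classes. By (E5), it is contained in the $\Pi^1_1$ set
\[Q=\{(u,v): v\in\Delta^1_1(u)\mbox{ and }(\forall x,y)\,(h(x)=u\wedge h(y)=v\rightarrow x\mathrel Ey)\}.\]
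By (E4), there is a $\Delta^1_1$ equivalence relation $F'$ with $F\subseteq F'\subseteq Q$. It is countable, and $h$ reduces $E$ to $F'$.
\end{proof}

We will need two ways to produce $\Delta^1_1$ codes for sets.

\begin{lem}\label{listing}
Let $\beta>0$ and let $S\subseteq\baire\times C_{<\beta}$ be $\Delta^1_1$. Suppose each section $S_y$ is nonempty, is $=^\beta$-invariant, and codes only objects in $\HYP(y)$. Then the map sending $y$ to the set of objects coded in $S_y$ is $\Delta^1_1$.
\end{lem}
\begin{proof}
Write $d^y_n$ for the $\Delta^1_1(y)$ real with index $n$, when $n$ is an index. By (E3), there is a $\Delta^1_1$ map $\nu$ on $S$ so that $d^y_{\nu(y,c)}$ and $c$ code the same object. The $\Sigma^1_1$ set $\{(y,\nu(y,c)):(y,c)\in S\}$ is contained in the $\Pi^1_1$ set of $(y,n)$ such that $d^y_n$ is defined and lies in $S_y$. Take a $\Delta^1_1$ set $I$ between them. Then the list of $d^y_n$ with $(y,n)\in I$ is a code for the required set.
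\end{proof}

\begin{lem}\label{singleton}
Suppose $s\in\s S_\beta$ is an atom or a subset of $\HYP(w)$. If there is a nonempty $\Sigma^1_1(w)$ set $Q$ consisting of codes for $s$, then $s\in\HYP(w)$.
\end{lem}
\begin{proof}
For atoms this is (E5). Otherwise, $c\in C_{<\beta}$ codes a member of $s$ if and only if it codes a member of the set coded by some, or equivalently every, element of $Q$. So the set of such $c$ is $\Delta^1_1(w)$, and we can apply Lemma \ref{listing} relative to $w$.
\end{proof}

\section{General Results}\label{general}

Fix $\alpha<\ck$, a Gandy--Harrington comeager Borel set $X$, and a Borel map $f:X\to\s S_\alpha$ such that
\[x\mathrel Ey\iff f(x)=f(y)\qquad(x,y\in X).\]
Let $T(x)$ be the transitive closure of $\{f(x)\}$. It determines $f(x)$, so it is also a complete invariant for $E\res X$. Fix Borel maps $t_n:X\to\s S_\alpha$ with $t_0=f$ and $T(x)=\{t_n(x):n\in\omega\}$.

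Fix also a Polish topology on $X$, giving the usual Borel sets, in which each of the following conditions on $z$ is clopen:
\begin{equation}\label{diagram}
t_m(z)=t_n(z),\qquad t_m(z)\in t_n(z),\qquad t_n(z)\mbox{ is an atom with $l^{th}$ digit }d.
\end{equation}
Choose $M$ to contain codes for all of this. Then every generic point is in $X$.

The main step is to show that anything an element of $T(x)$ can distinguish, a canonical map of the same rank can also distinguish.

\begin{prop}\label{key}
Let $\beta\leq\alpha$ and $i\in\omega$, and let $A\subseteq\baire$ and $D\subseteq A^2$ be $\Sigma^1_1$. Suppose that $t_i(x)\in\s S_\beta$ for every generic $x\in A$, and that $t_i(x)\neq t_i(y)$ for every generic $(x,y)\in D$. Then some canonical map into $\s S_\beta$ separates $D$.
\end{prop}

We prove this by induction on $\beta$. For the next three lemmas, fix $\beta,i,A,D$ as in the statement, and assume the proposition holds for all $\gamma<\beta$.

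\begin{lem}\label{theft}
Suppose $p\subseteq E\cap(A\times\baire)$ is a condition, $j\in\omega$, and $t_i(y)=t_j(z)$ for all generic $(y,z)\in p$. Then there are semicanonical maps $k,k':\baire\to\s S_\beta$ such that $k(y)=k'(z)$ for all $(y,z)\in p$ and $k$ separates $D\cap\pi_1(p)^2$.
\end{lem}
\begin{proof}
Let $F$ be the smallest equivalence relation on $\baire\times2$ which relates $(y,0)$ to $(z,1)$ for all $(y,z)\in p$. It is $\Sigma^1_1$, and $F$-related points have $E$-related first coordinates. For $u=(y,\epsilon)$, write $H(u)$ for $H(y)$. Write $y\sim y'$ when $(y,0)\mathrel F(y',0)$. If $(y,y')$ is generic and $y\sim y'$, then by (G) there is a generic path from $y$ to $y'$ whose steps are in $p$ or its inverse. So,
\begin{equation}\label{paths}
(y,y')\mbox{ generic and }y\sim y'\implies t_i(y)=t_i(y').
\end{equation}

Call a $\Delta^1_1$ map $K:\baire\times2\to\s S_\beta$ \textbf{admissible} if it is $F$-invariant and both $K(\cdot,0)$ and $K(\cdot,1)$ are semicanonical. This is $\Pi^1_1$ in an index for $K$, so the following set is $\Sigma^1_1$:
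\[D'=\{(x,y)\in D\cap\pi_1(p)^2: K(x,0)=K(y,0)\mbox{ for all admissible }K\}.\]

It suffices to show that $D'$ is empty. For then, by (E3) and separation, there is a $\Delta^1_1$ sequence of admissible maps $K_n$ such that each pair in $D\cap\pi_1(p)^2$ is separated by some $K_n(\cdot,0)$. If $\beta=0$, let $K(u)$ be the join of the reals $K_n(u)$. If $\beta>0$, let
\[K(u)=\{n*s:n\in\omega,\ s\in K_n(u)\}.\]
Then $K$ is admissible, and we can take $k=K(\cdot,0)$ and $k'=K(\cdot,1)$.

So suppose $D'\neq\emptyset$, and take a generic $(x,y)\in D'$. Then $t_i(x)\neq t_i(y)$. Either these are both atoms, or one of them has a member that the other lacks.

\emph{Case 1: both are atoms.} Some condition $D_1\subseteq D'$ forces them to be atoms and decides different values for one of their digits. By (G), generic points of $\pi_1(D_1)$ give the first value and generic points of $\pi_2(D_1)$ give the second. So by (\ref{paths}), the $\Sigma^1_1$ set of pairs in $\pi_1(D_1)\times\pi_2(D_1)$ related by $\sim$ has no generic element, and is therefore empty. By (E2), some $F$-invariant $\Delta^1_1$ set $S$ contains $\pi_1(D_1)\times\{0\}$ and misses $\pi_2(D_1)\times\{0\}$. Let $K$ take the values $\bar0$ on $S$ and $\bar1$ off $S$ if $\beta=0$, and the values $\{\bar0\}$ and $\{\bar1\}$ if $\beta>0$. This $K$ is admissible and contradicts $D_1\subseteq D'$.

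\emph{Case 2: one has a member that the other lacks.} The two possibilities are symmetric. So say there are $l\in\omega$, $\gamma<\beta$, and a condition $D_1\subseteq D'$ with
\[D_1\Vdash t_l(\dot x)\in\s S_\gamma\ \wedge\ t_l(\dot x)\in t_i(\dot x)\ \wedge\ t_l(\dot x)\notin t_i(\dot y).\]
Let $A_1=\pi_1(D_1)$. By (G), every generic $x\in A_1$ has $t_l(x)\in\s S_\gamma$ and $t_l(x)\in t_i(x)$. Let
\[D_2=\{(x,y')\in A_1^2:(\exists y)\ (x,y)\in D_1\mbox{ and }y\sim y'\}.\]
If $(x,y')\in D_2$ is generic, choose the witness $y$ so that $(x,y,y')$ is generic. Then $t_l(y')\in t_i(y')=t_i(y)$ by (\ref{paths}), while $t_l(x)\notin t_i(y)$. So $t_l(x)\neq t_l(y')$. By induction, some canonical $h:\baire\to\s S_\gamma$ separates $D_2$. Replacing $h$ by $0*h$, we may assume $h$ never takes the value $\bar1$.

Define two sets of pairs $(u,c)\in(\baire\times2)\times C_\gamma$:
\begin{itemize}
\item $(u,c)\in P$ if $c$ codes $\bar1$, or $c$ codes $h(y')$ for some $y'\in A_1$ with $(y',0)\mathrel Fu$;
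\item $(u,c)\in N$ if $c$ codes an object outside $H(u)$, or $c$ codes $h(x)$ for some $(x,y)\in D_1$ with $(y,0)\mathrel Fu$.
\end{itemize}
Both sets are $\Sigma^1_1$ and invariant under $F\times(=^\gamma)$. They are disjoint. Indeed, $P_u$ codes only objects in $H(u)$, since $h$ is canonical. And if $y'$ and $(x,y)$ witness the second clauses for the same $u$, then $(x,y')\in D_2$, so $h(x)\neq h(y')$.

By (E2), there is an invariant $\Delta^1_1$ set $S\supseteq P$ which misses $N$. Let $K(u)$ be the set of objects coded in $S_u$. This is a nonempty subset of $H(u)$ which depends only on the $F$-class of $u$. So $K$ is admissible by Lemma \ref{listing}. But for $(x,y)\in D_1$ we have $h(x)\in K(x,0)\sm K(y,0)$. This again contradicts $D_1\subseteq D'$.
\end{proof}

\begin{dfn}
A \textbf{label} is a triple $(B,k,k')$, where $B\subseteq\baire$ is $\Delta^1_1$, the maps $k,k':\baire\to\s S_\beta$ are semicanonical, and $k$ separates $D\cap B^2$.
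\end{dfn}

There are countably many labels, and the set of their indices is $\Pi^1_1$. The definition does not mention $f$, and the next lemma applies to all points, generic or not.

\begin{lem}\label{cover}
If $y\in A$ and $y\mathrel Ez$, then there is a label $(B,k,k')$ with $y\in B$ and $k(y)=k'(z)$.
\end{lem}
\begin{proof}
The set of counterexamples $(y,z)$ is $\Sigma^1_1$. Suppose it is nonempty and take a generic one. Since $T(y)=T(z)$, we have $t_i(y)=t_j(z)$ for some $j$. This is forced by a condition $p$ consisting of counterexamples. Take $k$ and $k'$ from Lemma \ref{theft}. By (E1), $k$ separates $D\cap B^2$ for some $\Delta^1_1$ set $B\supseteq\pi_1(p)$. Then the label $(B,k,k')$ shows that no pair in $p$ is a counterexample.
\end{proof}

\begin{lem}\label{large}
If $y\in A$, then there is a label $(B,k,k')$ with $y\in B$ and $k(y)\in H(y)$.
\end{lem}
\begin{proof}
Again the set of counterexamples is $\Sigma^1_1$. Suppose it is nonempty and let $y$ be a generic one. Give $T=T(y)$ the discrete topology, and consider
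\[Y=\{(z,u)\in X\times T^\omega: u\mbox{ is onto $T$ and }(\forall n)\ u(n)=t_n(z)\}.\]
A surjection $u$ satisfies $(\forall n)\ u(n)=t_n(z)$ exactly when the objects $u(n)$ and the objects $t_n(z)$ satisfy the same conditions from (\ref{diagram}). This is because an isomorphism of transitive sets which fixes atoms is the identity. So $Y$ is a nonempty $G_\delta$ set, and hence a Polish space. Note that $Y$ depends only on $T$, and that $z\mathrel Ey$ for every $(z,u)\in Y$.

By Lemma \ref{cover} and the Baire category theorem, there are a label $(B,k,k')$ with $y\in B$ and a nonempty basic open set $O\subseteq Y$ such that
\begin{equation}\label{fat}
k'(z)=k(y)\mbox{ for comeager many }(z,u)\in O.
\end{equation}
Since $y$ is a counterexample, there is $w\mathrel Ey$ with $k(y)\notin\HYP(w)$. This is a $\Sigma^1_1$ statement about $(y,w)$, so by (G) we may take $(y,w)$ to be generic.

We claim that $k(y)=k'(z_0)$ for some $z_0\in M[w]$. Since $T(w)=T$, the model $M[w]$ contains an enumeration of $T$, and so contains codes for $Y$ and $O$. By (\ref{fat}), the Borel set
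\[R=\{((z,u),(z',u'))\in O^2:k'(z)=k'(z')\}\]
is comeager in $O^2$. This set is coded in $M[w]$, and comeagerness of Borel sets is absolute. By the Kuratowski--Ulam theorem in $M[w]$, there is $(z_0,u_0)\in O\cap M[w]$ whose $R$-section is comeager in $O$. By absoluteness again, this section meets the set in (\ref{fat}). So $k'(z_0)=k(y)$, proving the claim.

Let $\tau\in M$ be a $\bb P_1$-name with $\tau[w]=z_0$. There is a condition $q\ni(y,w)$ such that $k(y')=k'(\tau[w'])$ for all generic $(y',w')\in q$. So the $\Sigma^1_1$ set
\[\{(y_1,y_2,w'):(y_1,w')\in q,\ (y_2,w')\in q,\mbox{ and }k(y_1)\neq k(y_2)\}\]
has no generic element, and is empty. Thus $k$ is constant on the $\Sigma^1_1(w)$ set $\{y':(y',w)\in q\}$, which contains $y$. This gives a nonempty $\Sigma^1_1(w)$ set of codes for $k(y)$. Since $k$ is semicanonical, $k(y)$ is an atom or a subset of $H(y)\subseteq\HYP(w)$. By Lemma \ref{singleton}, $k(y)\in\HYP(w)$, which contradicts our choice of $w$.
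\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Write $(B_n,k_n,k'_n)$ for the label with index $n$. The relation ``$n$ is an index for a label, $y\in B_n$, and $k_n(y)\in H(y)$'' is $\Pi^1_1$. By Lemma \ref{large} and (E3), it is uniformized by a $\Delta^1_1$ map $\nu$ on a $\Delta^1_1$ set $B\supseteq A$. Let
\[h(y)=\nu(y)*k_{\nu(y)}(y)\mbox{ for }y\in B,\qquad h(y)=\bar0\mbox{ for }y\notin B.\]
Then $h$ is canonical. Suppose $(x,y)\in D$. If $\nu(x)\neq\nu(y)$, then $h(x)\neq h(y)$ because the tags differ. If $\nu(x)=\nu(y)=n$, then $x,y\in B_n$, so $k_n(x)\neq k_n(y)$ and again $h(x)\neq h(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (1) and (2)]
For (2), let $f$ be the given reduction. Apply Lemma \ref{theft} with $\beta=\alpha$, $i=j=0$, $A=\baire$, $D=E^c$, and $p=E$. We get $\Delta^1_1$ maps $k,k':\baire\to\s S_\alpha$ such that $k$ separates $E^c$ and $k(y)=k'(z)=k(z)$ whenever $y\mathrel Ez$. So $k$ is a reduction.

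For (1), let $g$ be a Borel reduction of $E\res X$ to a countable Borel equivalence relation $F$ on $\baire$. By the Lusin--Novikov theorem, $f(x)=[g(x)]_F$ defines a Borel reduction to $=^1$. Choose the maps $t_n$ so that $t_1=g$. Proposition \ref{key}, with $\beta=0$, $i=1$, $A=\baire$, and $D=E^c$, gives a canonical map $h:\baire\to\baire$ separating $E^c$. Now apply Proposition \ref{criterion}.
\end{proof}

\subsection{Countable structures}

To handle arbitrary countable structures, we run a version of the Scott analysis from \cite{HjKL}. For a relation that is merely reducible to isomorphism, the basic questions in this analysis are analytic rather than Borel. So it does not directly produce a Borel reduction. By Theorem \ref{main}(2), this will not matter.

\begin{prop}\label{scott}
Let $1\leq\alpha<\omega_1$. Suppose $E$ is an equivalence relation on a Polish space $X$ which is classifiable by countable structures, and every $E$-class is $\bp0{1+\alpha+1}$. Then there is a $\sigma(\bs11)$-measurable reduction of $E$ to $=^\alpha$.
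\end{prop}
\begin{proof}
Let $x\mapsto\A_x$ be a Borel reduction to isomorphism of structures with universe $\omega$. Refining the topology, we may assume it is continuous. Fix a countable basis and a complete metric for $X$. For a structure $\A$, let
\[Y_\A=\{(z,u)\in X\times S_\infty:u\mbox{ is an isomorphism from $\A_z$ to $\A$}\}.\]
This is a closed set. It has a basis consisting of the sets
\[Y_\A(U,\mathbf a)=\{(z,u)\in Y_\A:z\in U\mbox{ and $u$ extends }\mathbf a\},\]
where $U$ is basic open and $\mathbf a$ is a finite injective sequence in $\omega$.

Let $\tp^0(\A,\mathbf a)$ be a real coding $\{U:Y_\A(U,\mathbf a)\neq\emptyset\}$. Fix an injection $\ip{\cdot,\cdot}:\alpha\times\omega\to\omega$, and for $0<\beta\leq\alpha$ let
\[\tp^\beta(\A,\mathbf a)=\{\ip{\gamma,|\mathbf b|}*\tp^\gamma(\A,\mathbf{ab}):\gamma<\beta,\ \mathbf{ab}\mbox{ injective}\}\in\s S_\beta.\]
Taking $\mathbf b$ empty shows that $\tp^\beta(\A,\mathbf a)$ determines $\tp^\gamma(\A,\mathbf a)$ for all $\gamma<\beta$. The map $x\mapsto\tp^\alpha(\A_x,\emptyset)$ is $E$-invariant. It is $\sigma(\bs11)$-measurable, since $\{x:Y_{\A_x}(U,\mathbf a)\neq\emptyset\}$ is analytic. We will show that it is a reduction.

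Say that $S\subseteq X$ has \textbf{level} $\beta$ if it is $\bp0{1+\beta}$. Say that $(\A,U,\mathbf a)$ \textbf{forces} $S$ if $z\in S$ for comeager many $(z,u)\in Y_\A(U,\mathbf a)$. We claim that if $S$ has level $\beta$, then whether this holds depends only on $S$, $U$, and $\tp^\beta(\A,\mathbf a)$.

A closed set $S$ is forced exactly when $Y_\A(U',\mathbf a)=\emptyset$ for all basic $U'\subseteq U\sm S$, which gives the claim for $\beta=0$. For $\beta>0$, write $X\sm S=\bigcup_nS_n$, where each $S_n$ has level less than $\beta$. Then $S$ is not forced exactly when there are $n$, $\mathbf b$, and $U'\subseteq U$ such that $Y_\A(U',\mathbf{ab})\neq\emptyset$ and $(\A,U',\mathbf{ab})$ forces $S_n$. By induction, this is determined by $\tp^\beta(\A,\mathbf a)$.

Now suppose $\tp^\alpha(\A_x,\emptyset)=\tp^\alpha(\A_y,\emptyset)$. We will build a point in $[x]_E\cap[y]_E$. Write each of these two classes in the form $\bigcap_m\bigcup_nS_{mn}$, where the $S_{mn}$ have level less than $\alpha$. Likewise, write each set of level $\beta>0$ which arises in this form, using sets of level less than $\beta$.

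At each stage we have a triple $(\A,U,\mathbf a)$ with $\A\in\{\A_x,\A_y\}$ and $Y_\A(U,\mathbf a)\neq\emptyset$. We also have finitely many \textbf{promised} sets, each of level less than $\alpha$ and each forced by the triple. To extend a triple is to shrink $U$ and lengthen $\mathbf a$, keeping $Y_\A(U,\mathbf a)$ nonempty. The following moves are always available, and they preserve all promises.
\begin{enumerate}
\item Switch to the other structure, keeping $U$. To do this, take $\gamma<\alpha$ bounding the levels of the promised sets, and replace $\mathbf a$ by a tuple in the other structure with the same $\tp^\gamma$. Promises are preserved by the claim.
\item If $\A=\A_x$, $[x]_E=\bigcap_m\bigcup_nS_{mn}$, and $m$ is given, extend the triple to force some $S_{mn}$, and promise that set. This is possible because $z\mathrel Ex$ for all $(z,u)\in Y_{\A_x}$. The same goes for $y$.
\item If $\bigcap_m\bigcup_nS_{mn}$ is a promised set of positive level and $m$ is given, extend the triple to force some $S_{mn}$, and promise that set.
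\item Extend the triple so that the new $U$ has small diameter and has closure inside the old one.
\end{enumerate}
Carry out every instance of (2) and (3), using (1) when needed and using (4) infinitely often. The sets $U$ shrink to a point $z$. A promised closed set meets every later $U$, so it contains $z$. By (3) and induction on level, every promised set contains $z$. So by (2), $z\in[x]_E\cap[y]_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Since $E$ is $\Delta^1_1$, it is $\bp0{1+\alpha+1}$ for some $1\leq\alpha<\ck$. Apply Proposition \ref{scott} to $E\res X$, using a Polish topology on $X$ which refines the usual one and has the same Borel sets. The resulting reduction to $=^\alpha$ is Borel on a smaller comeager Borel set. So by (2), $E$ is $\Delta^1_1$ reducible to $=^\alpha$. The usual coding of objects by graphs is a $\Delta^1_1$ reduction of $=^\alpha$ to isomorphism.
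\end{proof}

\begin{proof}[Proof of Theorem \ref{potential}]
The relation $=^\alpha$ is potentially $\bp0{1+\alpha+1}$ \cite{HjKL}, and this passes to any relation Borel reducible to it. Conversely, suppose $E$ is classifiable and potentially $\bp0{1+\alpha+1}$. Proposition \ref{scott} gives a $\sigma(\bs11)$-measurable reduction to $=^\alpha$. Relativize so that $E$ is a $\Delta^1_1$ relation on $\baire$ and $\alpha$ is recursive. The reduction is Borel on a Gandy--Harrington comeager Borel set, so Theorem \ref{main}(2) applies.
\end{proof}

\section{Applications}\label{applications}

Throughout this section, $\s C$ is any one of the following classes of Borel equivalence relations: the essentially countable ones, those Borel reducible to $=^\alpha$ for a fixed $\alpha<\omega_1$, or those classifiable by countable structures. We work on $\baire$ and relativize as needed.

\begin{cor}
The class $\s C$ is $\bp11$ in the codes. Essential countability and classifiability by countable structures are lightface $\Pi^1_1$ in the codes.
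\end{cor}
\begin{proof}
Let $c$ code $E$. By the proof of Theorem \ref{main}(1) and Proposition \ref{criterion}, $E$ is essentially countable if and only if some $\Delta^1_1(c)$ map $h:\baire\to\baire$ is canonical relative to $c$ and separates $E^c$. If $a$ codes $\alpha$, then $E$ is Borel reducible to $=^\alpha$ if and only if it has a $\Delta^1_1(c,a)$ reduction. And $E$ is classifiable if and only if there are a $c$-recursive ordinal $\alpha$ and a $\Delta^1_1(c)$ reduction to $=^\alpha$. Each of these statements quantifies over natural numbers in front of a $\Pi^1_1$ condition.
\end{proof}

Next, membership in $\s C$ can be checked one fiber at a time, with no uniformity assumption.

\begin{cor}
Let $E$ be a Borel equivalence relation and let $\rho:\baire\to\baire$ be an $E$-invariant Borel map. If $E\res\rho^{-1}(z)\in\s C$ for every $z$, then $E\in\s C$.
\end{cor}
\begin{proof}
Assume $E$ and $\rho$ are $\Delta^1_1$. First suppose that each fiber is reducible to $=^\alpha$, where we may assume $\alpha$ is recursive. By Theorem \ref{main}, the fiber over $z$ has a $\Delta^1_1(z)$ reduction $h_z$. By (E3), we can choose an index for $h_z$ in a Borel way. Joining $\rho(x)$ to every atom of $h_{\rho(x)}(x)$ gives a Borel reduction of $E$ to $=^\alpha$.

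If the fibers are classifiable, then by Theorem \ref{potential} they are all reducible to one $=^\alpha$, which depends only on the Borel rank of $E$. If the fibers are essentially countable, choose canonical maps $h_z$ in the same way and apply Proposition \ref{criterion} to $x\mapsto(\rho(x),h_{\rho(x)}(x))$.
\end{proof}

The standard proofs that a relation is not in $\s C$, such as those using turbulence, are Baire category arguments. The next result says that category always suffices.

\begin{cor}\label{category}
A Borel equivalence relation $E$ is not in $\s C$ if and only if there is a nonempty Borel set $Y$, with a Polish topology giving the usual Borel sets, such that $E\res Z\notin\s C$ for every nonmeager Borel $Z\subseteq Y$.
\end{cor}
\begin{proof}
If there is such a $Y$, then clearly $E\notin\s C$. For the converse, assume $E$ is $\Delta^1_1$ and that no open subset of $\baire_{low}$ in the Gandy--Harrington topology can serve as $Y$. Then there are Borel sets $Z_n$ with comeager union and reductions $f_n$ witnessing $E\res Z_n\in\s C$.

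For $x\in\bigcup_nZ_n$, let $n$ be least such that $Z_n$ meets $[x]_E$. Choose $x'\in Z_n\cap[x]_E$ by Jankov--von Neumann uniformization, and send $x$ to $(n,f_n(x'))$. This is a $\sigma(\bs11)$-measurable reduction to the disjoint union of the targets of the $f_n$. It is Borel on a comeager Borel set, so $E\in\s C$ by Theorem \ref{main}.
\end{proof}

Every countable Borel equivalence relation on a Polish space is hyperfinite on a comeager set \cite[Theorem 12.1]{KM}. So Corollary \ref{category} and Theorem \ref{main} both fail for reducibility to $E_0$. Whether a hyperfinite $\Delta^1_1$ relation has a $\Delta^1_1$ witness cannot be decided by looking at a comeager set.

Finally, under determinacy, any assignment of hereditarily countable invariants to a Borel equivalence relation can be replaced by a Borel one.

\begin{cor}[$\mathrm{ZF}+\mathrm{DC}+\mathrm{AD}$]
Let $E$ be a Borel equivalence relation. If $\baire/E$ injects into the hereditarily countable sets, then $E$ is classifiable by countable structures. If $\baire/E$ injects into $\s S_\alpha$, then $E$ is Borel reducible to $=^\alpha$.
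\end{cor}
\begin{proof}
Under AD, every relation between Polish spaces with nonempty sections has a Borel uniformization on a comeager set. Apply this on $\baire_{low}$ to choose a code for the invariant of $x$. A hereditarily countable set $s$ is determined by the isomorphism type of the transitive closure of $\{s\}$. So we get a Borel reduction, to isomorphism or to $=^\alpha$ respectively, on a comeager Borel set. Let $a$ be a real coding all of this. Apply Theorem \ref{main} in $L[a]$ and use Shoenfield absoluteness.
\end{proof}

\end{document}
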